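# The weak Palis conjecture for flows, and spectral decomposition of star flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold, the vector fields that are Morse–Smale or have a horseshoe form a $C^1$-open and dense set. This is the $C^1$ weak Palis conjecture for flows. It was known in dimension at most three and for flows without singularities. We also show that a sectional-hyperbolic singular chain class can be destroyed by a smooth perturbation whenever its entropy is smaller than its area expansion rate. Consequently, an open and dense set of star flows has finitely many chain recurrence classes.

## 1. Introduction

Let $M$ be a closed manifold and $\mathcal X^k(M)$ the space of $C^k$ vector fields. Unless stated otherwise we use the $C^1$ topology. A *critical element* is a singularity or a periodic orbit. A *class* is a chain recurrence class, and it is *trivial* if it is a single critical element. A field is *star* if all critical elements of all nearby fields are hyperbolic.

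Da Luz [dL] showed that in dimension five a star flow can robustly have singularities of different indices in one class. So singular hyperbolicity does not describe all star flows, nor all flows far from homoclinic bifurcations. Her example leaves untouched two basic conjectures on singular flows: the weak Palis conjecture, and the generic finiteness of the number of classes of a star flow. We prove both.

### The weak Palis conjecture

Let $\mathcal{MS}$ be the set of Morse–Smale fields. Let $\mathcal H$ be the set of fields with a *horseshoe*, that is, a transverse homoclinic orbit of a hyperbolic periodic orbit. Both sets are open. Palis [Pa] conjectured that their union is dense.

For $C^1$ diffeomorphisms this was proved by Pujals–Sambarino [PS] in dimension two, by Bonatti–Gan–Wen [BGW] in dimension three, and by Crovisier [Cr] in general. For flows beyond surfaces, the best previous results are the following.

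- Gan and D. Yang [GY] proved the conjecture in dimension three.
- Xiao and Zheng [XZ] proved it for fields without singularities, in any dimension.
- Gan, J. Yang and R. Zheng [GYZ] treated Lyapunov stable classes in any dimension. For generic fields away from homoclinic tangencies, such a class is trivial or is a homoclinic class.

Singular classes of saddle type in dimension at least four remained open. Our main result settles the conjecture.

**Theorem A.** *For every closed manifold $M$, the set $\mathcal{MS}\cup\mathcal H$ is open and dense in $\mathcal X^1(M)$.*

### Star flows

Zhu, Gan and Wen [ZGW] (see also [SGW]) conjectured that generic star flows have finitely many classes, all singular hyperbolic. Da Luz disproved the second assertion, and Bonatti and da Luz [BdL] replaced it by multisingular hyperbolicity. Pacifico, F. Yang and J. Yang [PYY] reduced the first assertion to excluding sectional-hyperbolic singular classes of zero entropy.

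**Theorem B.**

1. *For a generic star field, the chain recurrent set is a finite disjoint union of singularities and homoclinic classes.*
2. *On an open and dense subset of the star fields, the number of classes is finite and locally constant.*

A compact invariant set is *sectional-hyperbolic with rate $\lambda>0$* if it has a dominated splitting $E\oplus F$ such that $E$ is uniformly contracted, $\dim F\ge2$, and $D\phi_t$ multiplies the area of every $2$-plane in $F$ by at least $\mathrm{const}\cdot e^{\lambda t}$ for $t\ge0$. We deduce Theorem B from the next result, which has no genericity hypothesis.

**Theorem C.** *Let $C$ be a nontrivial class of $X\in\mathcal X^1(M)$ containing a singularity $\sigma$. Suppose that the singularities of $C$ are hyperbolic, that $C$ is sectional-hyperbolic with rate $\lambda$, and that $h_{\rm top}(X|_C)<\lambda$. Then there is a $C^\infty$ field $P$, vanishing near $\sigma$, such that for Lebesgue almost every small $s$ the class of $\sigma$ for $X+sP$ is $\{\sigma\}$.*

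*Consequently, for $1\le k\le\infty$ and $C^k$-generic $X$, every nontrivial class that contains a singularity and is sectional-hyperbolic with rate $\lambda$ has entropy at least $\lambda$.*

A recent preprint of Rego and Vivas [RV] states that a nontrivial sectional-hyperbolic class of a $C^1$-generic field is a homoclinic loop, a union of saddle connections, or robustly a homoclinic class. They present this as a partial answer, but combined with the Kupka–Smale theorem and [PYY] it would also yield Theorem B. Our proof is independent of [RV], whose statement gives neither Theorem A nor Theorem C.

### Method and scope

As in [GY], a nontrivial singular class of a generic field yields an open set in which homoclinic loops of a singularity are dense. We unfold one loop into a periodic orbit $\gamma$, as in Shilnikov [S1]. The new step is to use the density of loops a second time, at the unfolded field. The second loop lies in the closure of $W^u(\gamma)$. We show that it also passes near $W^s(\gamma)$, at a place where the connecting lemma applies. No hyperbolicity or domination of the class is needed.

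Theorem C is a parameter exclusion in the spirit of Palis–Takens [PT], with entropy in place of fractal dimension.

We do not show that the horseshoe lies in the class of the singularity, so the stronger conjecture of [BGY] is not settled here. Nor do we claim finiteness for every star field.

## 2. Tools

Write $CR(X)$ for the chain recurrent set and $C(\sigma,X)$ for the class of $\sigma$. A *loop* of a hyperbolic singularity $\sigma$ is a regular orbit in $W^s(\sigma)\cap W^u(\sigma)$. Besides standard invariant manifold theory [HPS] and the Kupka–Smale theorem, we use the following results.

**(F1) Chain recurrence** [Co]. The relation "$x$ and $y$ lie in the same class of $X$" is closed in $(X,x,y)$. Hence $CR(X)$ and the class of a hyperbolic singularity vary upper semicontinuously with $X$, and continuously at generic points of $\mathcal X^k(M)$. The flow restricted to a class is chain transitive. A hyperbolic critical element with trivial class is isolated in $CR(X)$. A nontrivial class of a hyperbolic singularity $\sigma$ meets both $W^s(\sigma)\setminus\{\sigma\}$ and $W^u(\sigma)\setminus\{\sigma\}$.

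**(F2) Generic classes** ([BC]; see [GY, SGW] for flows). For generic $X$, the class of a singularity $\sigma$ is contained in $\overline{W^u(\sigma)}$, and the class of a periodic orbit is its homoclinic class.

**(F3) The uniform connecting lemma** [H, WX, W]. Let $w$ be neither singular nor periodic for $Z$, and let $\mathcal V$ be a neighborhood of $Z$. There are $\rho,T>1$, $\delta_0>0$ and a neighborhood $\mathcal V_1$ of $Z$ with the following property. Let $Z_1\in\mathcal V_1$ and $0<\delta\le\delta_0$, and let $x,y$ lie outside the tube $\bigcup_{0\le t\le T}B(\phi_t^{Z_1}(w),\delta)$. Suppose the forward $Z_1$-orbit of $x$ and the backward $Z_1$-orbit of $y$ meet $B(w,\delta/\rho)$. Then $y$ is on the forward orbit of $x$ for some field in $\mathcal V$ that equals $Z_1$ outside the tube.

**(F4) Shilnikov's theorem** [S2, HS]. Suppose $Y$ has a loop at a hyperbolic singularity whose eigenvalues nearest the imaginary axis are exactly one simple non-real pair. Then $Y\in\overline{\mathcal H}$. (Shilnikov obtains horseshoes under smoothness and general position conditions, which a small perturbation preserving the loop achieves.)

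**(F5) The nonsingular case** [XZ, Theorem 1]. On any closed manifold, a field without singularities belongs to $\overline{\mathcal{MS}\cup\mathcal H}$.

**(F6) The entropy dichotomy** [PYY, Theorem A]. Let $C$ be a nontrivial class of a generic star field $X$. If $C$ has positive entropy, it is isolated and contains a periodic orbit. If $C$ has zero entropy, it contains a singularity and is sectional-hyperbolic for $X$ or $-X$.

**(F7)** [BdL]. On an open and dense subset of the star fields, every class without singularities is a hyperbolic basic set.

We use (F3) in the following form.

**Lemma 1.** *Let $Z_j\to Z$, and let $\gamma_j$ be hyperbolic critical elements of $Z_j$ converging to a compact set $\Lambda$ in the Hausdorff metric. Let $w\notin\Lambda$ be neither singular nor periodic for $Z$, and suppose*
$$d(w,W^u(\gamma_j))\to0,\qquad d(w,W^s(\gamma_j))\to0 .$$
*Then every neighborhood of $Z$ contains a field for which some $\gamma_j$ is a hyperbolic critical element with a homoclinic orbit. If the $\gamma_j$ are periodic, then $Z\in\overline{\mathcal H}$.*

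*Proof.* Take the constants of (F3). Since $\Lambda$ is $Z$-invariant, it misses $\phi^Z_{[0,T]}(w)$. Fix $\delta$ so small that, for large $j$, the tube for $Z_j$ misses a fixed neighborhood $O$ of $\Lambda$.

For large $j$, choose $x\in W^u(\gamma_j)$ whose backward orbit stays in $O$ and whose forward orbit meets $B(w,\delta/\rho)$. Choose $y\in W^s(\gamma_j)$ symmetrically. Then (F3) joins $x$ to $y$ without changing $Z_j$ on $O$, which gives the homoclinic orbit. A homoclinic orbit of a hyperbolic periodic orbit can be made transverse by an arbitrarily small perturbation. ∎

## 3. Persistent loops produce horseshoes

**Proposition 2.** *Let $\mathcal U$ be a nonempty open set of fields $Y$ having a hyperbolic singularity $\sigma_Y$ that depends continuously on $Y$. If the fields with a loop at $\sigma_Y$ are dense in $\mathcal U$, then $\mathcal U\cap\mathcal H\neq\emptyset$.*

### Step 0. Reductions

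The hypothesis passes to nonempty open subsets of $\mathcal U$. So we may assume that the eigenvalues of $\sigma_Y$ nearest the imaginary axis are, throughout $\mathcal U$, either one simple non-real pair or one simple real eigenvalue. The first case is (F4).

In the second case we reverse time if necessary, so that this eigenvalue is negative. Then
$$T_\sigma M=E^{ss}\oplus E^c\oplus E^u,$$
where $E^c$ is its eigenline. We allow $E^{ss}=0$.

The strong stable manifold $W^{ss}$ divides $W^s(\sigma_Y)$ into two halves $W^+$ and $W^-$, each taken to include $W^{ss}$. After shrinking $\mathcal U$ we can label them continuously in $Y$. The fields with a loop in $W^+$ and those with a loop in $W^-$ cannot both be nowhere dense. Shrinking $\mathcal U$ again and choosing the labels, we may assume:

$$\text{the fields with a loop in }W^+\text{ are dense in }\mathcal U.\tag{$*$}$$

### Step 1. A loop and its unfolding

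There is a smooth $Y\in\mathcal U$ that is linear in a chart at $\sigma$ and has a loop $\Gamma\subset W^+\setminus W^{ss}$. To get it, take a field given by $(*)$ and approximate it by a smooth field that is linear near its singularity. Compact parts of $W^u$, $W^s$ and $W^{ss}$ move only slightly. So a small perturbation in a fixed flow box along the old loop reconnects $W^u$ to $W^+\setminus W^{ss}$.

After rescaling time and coordinates, $Y$ is given near the box $\{|x|\le1,\ |h|\le1,\ |y|\le1\}$ by
$$\dot x=Ax,\qquad \dot h=-h,\qquad \dot y=By .$$
The Euclidean norms can be chosen so that $\langle Ax,x\rangle\le-\kappa|x|^2$ and $\langle By,y\rangle\ge\kappa|y|^2$ for some $\kappa>1$. Locally $W^+=\{y=0,\ h\ge0\}$.

We take the box small enough that $\Gamma$ meets it only in an initial and a final half-orbit. Since $x/h\to0$ along the final one, we may assume that $\Gamma$ enters the box at $p=(x_p,1,0)$ with $|x_p|<1/2$. Let $q$ be the point where it leaves the box. Put
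$$K=\{(x,h,0):\ h\ge0,\ \max(|x|,h)=1\}.$$
This is a compact fundamental domain of $W^+$, and $K\cap\overline\Gamma=\{p\}$.

On $\Sigma=\{h=1\}$ use coordinates $(x,y)$. On $\Sigma'=\{|y|=1\}$ write points as $(\xi,\eta,\theta)$ and put $u=(\eta,\theta)$. Using a chart on the unit sphere, we regard $u$ as a vector with the same dimension as $y$, vanishing at $q$.

Let $T$ be the transition map along $\Gamma$, from a neighborhood of $q$ in $\Sigma'$ to a neighborhood of $p$ in $\Sigma$. By a perturbation in a flow box along $\Gamma$, we may assume that the derivative of the $y$-component of $T$ with respect to $u$ is invertible at $q$. Perturbing in the same flow box, we obtain fields $Y_\mu\to Y$ with transition maps
$$T_\mu(\xi,\eta,\theta)=T(\xi,\eta-\mu,\theta).$$
We consider only small $\mu>0$.

By the implicit function theorem, near $q$ and $p$ the equation $T_\mu(\xi,u)=(x',y')$ is equivalent to
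$$u=(\mu,0)+F(\xi,y'),\qquad x'=G(\xi,y'),\tag{1}$$
where $F,G$ are smooth, $F(0,0)=0$ and $G(0,0)=x_p$. Let $L\ge1$ bound their derivatives. Then
$$|\eta-\mu|\le|u-(\mu,0)|\le L(|\xi|+|y'|).\tag{2}$$

A point $(x,y)\in\Sigma$ of the box leaves it at $(\xi,u)$ exactly when $\eta>0$ and, with $t=-\log\eta$,
$$\xi=S(x,u):=e^{tA}x,\qquad y=U(u):=e^{-tB}\theta .$$
These maps satisfy
$$|S|,\ |U|\le\eta^\kappa,\qquad \|DS\|,\ \|DU\|=O(\eta^{\kappa-1}).\tag{3}$$

### Step 2. The periodic orbit

Put
$$R_\mu=\{(x,y):\ |x|\le1,\ |y|\le\mu/(4L)\},\qquad J_\mu=\{u:\ |u-(\mu,0)|\le\mu/2\}.$$
For $(x,y')\in R_\mu$ and small $\mu$, estimate (3) shows that
$$u\mapsto(\mu,0)+F(S(x,u),y')$$
is a contraction of $J_\mu$ into its interior. Let $u=u(x,y')$ be its fixed point, and set
$$f(x,y')=G(S(x,u),y'),\qquad g(x,y')=U(u).$$
Then
$$\Pi_\mu:\ (x,g(x,y'))\longmapsto(f(x,y'),y'),\qquad (x,y')\in R_\mu,$$
is a branch of the return map of $Y_\mu$ to $\Sigma$. By (3) and implicit differentiation,
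$$|g|=O(\mu^\kappa),\qquad |f-x_p|=O(\mu),$$
$$\|Dg\|+\|\partial_xf\|=O(\mu^{\kappa-1}),\qquad \|\partial_{y'}f\|=O(1).$$
Fix a large constant $b>L$. For small $\mu$, the map $(f,g)$ sends $R_\mu$ into its interior and is $\frac12$-Lipschitz for the norm $\max(|x|,b|y|)$.

The orbits of $\Pi_\mu$ are the sequences in $R_\mu$ satisfying
$$x_{i+1}=f(x_i,y_{i+1}),\qquad y_i=g(x_i,y_{i+1}).$$
This is a fixed point problem for a contraction in the supremum norm. That is so for two-sided sequences, for forward sequences with $x_0$ prescribed, and for backward sequences with $y_0$ prescribed. We obtain the following.

- $\Pi_\mu$ has a unique fixed point. It is hyperbolic, since the linearized equations have no nonzero bounded two-sided solution. Let $\gamma_\mu$ be its orbit under $Y_\mu$. Then $\gamma_\mu\to\overline\Gamma$ as $\mu\to0$.
- The points with an infinite forward $\Pi_\mu$-orbit form a $C^1$ graph $y=s_\mu(x)$ over $\{|x|\le1\}$. It lies in $W^s(\gamma_\mu)$ and has Lipschitz constant at most $1/(2b)$.
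- The points with an infinite backward $\Pi_\mu$-orbit form a $C^1$ graph over $\{|y|\le\mu/(4L)\}$. It lies in $W^u(\gamma_\mu)$.

The last graph crosses $\{y=0\}$ transversally. So $W^u(\gamma_\mu)$ has a transverse intersection with $W^s(\sigma)$. This persists under perturbation, and the inclination lemma gives:

**(a)** *For $Z$ close enough to $Y_\mu$, the manifold $W^u(\sigma_Z)$ lies in the closure of the unstable manifold of the continuation of $\gamma_\mu$.*

Next we show that $W^s(\gamma_\mu)$ approaches all of $K$.

**(b)** *For every $w\in K$, we have $d(w,W^s(\gamma_\mu))\to0$ as $\mu\to0$.*

*Proof.* By density it suffices to treat $w=(x,h,0)$ with $h>0$.

For $\xi$ in a small ball independent of $\mu$, the contraction principle solves $y'=s_\mu(G(\xi,y'))$, continuously in $\xi$ and with $|y'|\le\mu/(4L)$. By (1) and (2), the set $W^s(\gamma_\mu)\cap\Sigma'$ therefore contains a continuous graph $u=(\eta_\mu(\xi),\theta_\mu(\xi))$ over this ball, with
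$$|\eta_\mu(\xi)-\mu|\le L|\xi|+\mu/4 .$$

Fix $t_0$ so large that $e^{tA}x$ lies in the ball for $t\ge t_0$ and $he^{-t_0}>Le^{-\kappa t_0}$. For small $\mu$, the function
$$t\mapsto he^{-t}-\eta_\mu(e^{tA}x)$$
is positive at $t_0$ and tends to $-\eta_\mu(0)<0$. So it vanishes at some $t>t_0$. The point $(x,h,e^{-tB}\theta_\mu(e^{tA}x))$ then reaches the graph at time $t$, and it lies within $e^{-\kappa t_0}$ of $w$. Since $t_0$ is arbitrarily large, (b) follows. ∎

### Step 3. Backward orbits of points of $K$

**(c)** *Let $\mu_n\to0$ and $z_n\in K\setminus W^u(\gamma_{\mu_n})$. Along a subsequence, there are points $w_n$ on the $Y_{\mu_n}$-orbit of $z_n$ that converge to a point of $K\setminus\{p\}$.*

*Proof.* If $z_n\not\to p$, take $w_n=z_n$. Otherwise $z_n\in R_{\mu_n}$ for large $n$. Since $z_n\notin W^u(\gamma_{\mu_n})$, its backward $\Pi_{\mu_n}$-orbit is finite. It ends at a point $(x_n',y_n')\in R_{\mu_n}$ that is not in the image of $\Pi_{\mu_n}$. As $y_n'\to0$, we are done unless $x_n'\to x_p$.

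In that case $(x_n',y_n')=T_{\mu_n}(\xi_n,u_n)$ with $(\xi_n,u_n)\to q$, and (2) gives
$$\eta_n\ge\tfrac34\mu_n-L|\xi_n| .$$
In particular $(\xi_n,\eta_n)\neq0$. So the backward orbit of $(\xi_n,u_n)$ leaves the box after a finite time $t_n\to\infty$. It does so at a point $w_n=(x_n,h_n,y_n)$ with $\max(|x_n|,|h_n|)=1$ and $y_n\to0$. Since $|\xi_n|\le e^{-\kappa t_n}$,
$$h_n=e^{t_n}\eta_n\ge-Le^{(1-\kappa)t_n}\to0 .$$
Hence a subsequence of $w_n$ converges to some $w\in K$.

Suppose $w=p$. Then $h_n=1$ for large $n$, so $\xi_n=S(x_n,u_n)$ and $|\xi_n|\le\eta_n^\kappa=o(\eta_n)$. Now (2) gives first $\eta_n\le2\mu_n$, and then $u_n\in J_{\mu_n}$. Thus $u_n=u(x_n,y_n')$ and $(x_n',y_n')=\Pi_{\mu_n}(x_n,y_n)$. This contradicts the choice of $(x_n',y_n')$. ∎

### Step 4. The second loop

Fix $\mu_n\to0$ with $Y_n:=Y_{\mu_n}\in\mathcal U$, and write $\gamma_n=\gamma_{\mu_n}$. By $(*)$, for each $n$ there are fields $Z_{n,j}\to Y_n$ with loops $\Gamma_{n,j}\subset W^+$. Let $\gamma_{n,j}$ be the continuation of $\gamma_n$ for $Z_{n,j}$.

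Passing to a subsequence in $j$, we may assume that $\overline{\Gamma_{n,j}}$ converges to a compact $Y_n$-invariant set $Q_n$. Local stable and strong stable manifolds vary continuously, so $Q_n$ contains a point $z_n\in K$. By (a),
$$d(z,W^u(\gamma_{n,j}))\to0\ \text{ as }j\to\infty,\qquad\text{for every }z\in Q_n.\tag{4}$$

*Case 1: $z_n\in W^u(\gamma_n)$ for some $n$.* Then $\gamma_n\subset Q_n$. Let $O$ be a small compact isolating neighborhood of $\gamma_n$ that misses $\sigma$. Take points of $\Gamma_{n,j}$ converging to $\gamma_n$, and follow them backward until they first reach $\partial O$. The times needed tend to infinity. So the points reached accumulate at some $w\in Q_n\cap\partial O$ whose forward $Y_n$-orbit stays in $O$.

Thus $w\in W^s(\gamma_n)\setminus\gamma_n$, and $d(w,W^s(\gamma_{n,j}))\to0$. By (4), Lemma 1 applies with $Z=Y_n$ and $\Lambda=\gamma_n$. Hence $Y_n\in\overline{\mathcal H}$.

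*Case 2: $z_n\notin W^u(\gamma_n)$ for all $n$.* By (c), along a subsequence there are points $w_n\in Q_n$ converging to some $w\in K\setminus\{p\}$. By (4), (b) and the continuity of compact parts of stable manifolds, we can choose $j=j(n)$ so large that
$$Z_{n,j}\to Y,\qquad \gamma_{n,j}\to\overline\Gamma,$$
$$d(w,W^u(\gamma_{n,j}))\to0,\qquad d(w,W^s(\gamma_{n,j}))\to0 .$$
The point $w$ is not in $\overline\Gamma$. It is a regular point of $W^s(\sigma)$, so it is not periodic for $Y$. Lemma 1 applies with $Z=Y$ and $\Lambda=\overline\Gamma$. Hence $Y\in\overline{\mathcal H}$.

In both cases the open set $\mathcal U$ meets $\mathcal H$. This proves Proposition 2. ∎

## 4. Proof of Theorem A

We first extend (F5) to fields whose singularities take no part in the recurrence.

**Lemma 3.** *If all singularities of $X$ are hyperbolic and have trivial classes, then $X\in\overline{\mathcal{MS}\cup\mathcal H}$.*

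*Proof.* By (F1), the set $R=CR(X)\setminus\mathrm{Sing}(X)$ is compact. Choose a smooth $\chi:M\to[0,1]$ equal to $1$ on an open set $V\supset R$ and to $0$ near $\mathrm{Sing}(X)$. On $M\times S^1$, where $S^1=\mathbb R/2\pi\mathbb Z$, define
$$\hat X=(X,\,-c\sin\vartheta),\qquad \tilde X=(X,\,-c\chi\sin\vartheta+1-\chi).$$
Take $c$ so large that $M\times\{0\}$ and $M\times\{\pi\}$ are normally hyperbolic for $\hat X$.

The field $\tilde X$ has no singularities. Its chain recurrent set projects into $CR(X)$, and over $R$ its flow is a product. So $CR(\tilde X)$ consists of $R\times\{0,\pi\}$ and the hyperbolic periodic orbits $\{\sigma\}\times S^1$, for $\sigma\in\mathrm{Sing}(X)$.

By (F5) there are fields $\tilde Y_n\to\tilde X$, each of which is Morse–Smale or has a horseshoe. Put $\hat Y_n=\tilde Y_n+\hat X-\tilde X$. Then $\hat Y_n\to\hat X$, and $\hat Y_n=\tilde Y_n$ on $V\times S^1$.

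By [HPS], for $i\in\{0,\pi\}$ and large $n$, the field $\hat Y_n$ has an invariant $C^1$ graph $\vartheta=g_n^i(x)$, with $g_n^i\to i$ in $C^1$. This graph contains every full orbit that stays in a fixed neighborhood of $M\times\{i\}$. Let $Y_n^i(x)$ be the $M$-component of $\hat Y_n(x,g_n^i(x))$. Then $Y_n^i\to X$ in $\mathcal X^1(M)$, and the projection to $M$ conjugates the flow on the graph to the flow of $Y_n^i$. Now let $n$ be large.

Suppose $\tilde Y_n$ has a horseshoe. The closure of the homoclinic orbit is connected and chain recurrent, so by (F1) it lies close to $CR(\tilde X)$. It cannot lie in an isolating neighborhood of an orbit $\{\sigma\}\times S^1$. So it lies near $R\times\{i\}$ for some $i$, and hence in the graph of $g_n^i$. Thus $Y_n^i$ has a hyperbolic periodic orbit with a homoclinic orbit, and $Y_n^i\in\overline{\mathcal H}$.

Suppose $\tilde Y_n$ is Morse–Smale. By (F1), $CR(Y_n^0)$ consists of hyperbolic singularities and of classes contained in $V$. These classes lift to the graph as subsets of $CR(\tilde Y_n)$. So $CR(Y_n^0)$ is a finite union of hyperbolic critical elements. This property is open by (F1), and a Kupka–Smale field having it is Morse–Smale. Hence $Y_n^0\in\overline{\mathcal{MS}}$. ∎

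*Proof of Theorem A.* Let $\mathcal U$ be a nonempty open set disjoint from $\mathcal H$. We show that it meets $\mathcal{MS}$.

Shrink $\mathcal U$ so that the singularities are hyperbolic, constant in number, and vary continuously. By Proposition 2, for each singularity the fields with a loop at it are nowhere dense in $\mathcal U$. So after shrinking again, no field in $\mathcal U$ has a loop.

Take $X\in\mathcal U$ satisfying (F2). Suppose a singularity $\sigma$ had a nontrivial class. By (F1) and (F2) there would be a point $w\in\overline{W^u(\sigma)}\cap W^s(\sigma)\setminus\{\sigma\}$. Lemma 1, with $Z_j=X$ and $\gamma_j=\sigma$, would then give a field in $\mathcal U$ with a loop.

So all singularities of $X$ have trivial classes. By Lemma 3, $\mathcal U$ meets $\mathcal{MS}$. ∎

## 5. Proof of Theorem C

The notation of this section is independent of Section 3. Fix $\nu$ with $h_{\rm top}(X|_C)<\nu<\lambda$. We will push $W^u(\sigma)$ in the weak stable direction, and show that an orbit segment of length $T$ then determines the parameter up to $O(e^{-\nu T})$.

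We make our choices in this order: the metric and $\varepsilon$; then $a$ and $N$; then $r$; then $L$; then $P$; and finally $\delta$ and $s_0$.

### 5.1. Linear estimates

Sectional hyperbolicity is robust. For fields $Y$ near $X$, the maximal invariant set $\Lambda_Y$ in a fixed small neighborhood of $C$ is sectional-hyperbolic, with uniform constants and a rate larger than $\nu$. Its bundles depend continuously on the point and on $Y$. We have $Y(z)\in F_z$ on $\Lambda_Y$, since a nonzero $E$-component would grow without bound in backward time.

At each singularity of $C$ we have $F=E^c\oplus E^u$, where $E^u$ is the unstable space and $E^c$ is a line with eigenvalue $-\alpha<0$. Indeed, area expansion allows at most one contracting direction in $F$. There is at least one, because $C$ contains a regular orbit in the stable manifold, and this orbit is tangent to $F$. The eigenvalues on $E$ have real part less than $-\alpha$. Those on $E^u$ have real part at least $\alpha+\lambda$.

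Choose a chart centered at each singularity of $C$, and a Riemannian metric that is Euclidean in these charts. We can arrange that $E,E^c,E^u$ are orthogonal and that the linear part $A$ of $X$ satisfies
$$\langle Aw,w\rangle<-\alpha|w|^2\ \text{ on }E\setminus\{0\},\qquad \langle Aw,w\rangle\ge\beta|w|^2\ \text{ on }E^u,$$
with $\beta-\alpha-2\varepsilon>\nu$ for some $\varepsilon>0$. Here $A,\alpha,\beta$ depend on the singularity. Write $w=(w^s,w^c,w^u)$ for the three components.

At a regular point $z\in\Lambda_Y$, let $\pi$ be the orthogonal projection onto $\mathcal N_z=Y(z)^\perp$. Put
$$\psi_t=\pi D\phi_t,\qquad \|v\|=|Y(z)|\,|v|,\qquad \mathcal C_a=\{v:\ \mathrm{dist}(v,F_z)\le a|v|\}.$$
There are $a\in(0,1/10)$ and $N$, with $e^{\nu N}>4$, such that for $v\in\mathcal N_z\cap\mathcal C_a$ and $t\ge N$,
$$\psi_tv\in\mathcal C_{a/2},\qquad \|\psi_tv\|\ge2e^{\nu t}\|v\|.\tag{5}$$
To see this, write $v=v_E+v_F$. For small $a$ we have $|v_E|\le|v|/2\le|\pi v_F|$. Since $Y\in F$, the length $|\pi D\phi_tv_F|$ is at least $|\pi v_F|$ times the conorm of $D\phi_t|_F$. By domination, $D\phi_tv_E$ is negligible in comparison when $t$ is large. Finally, $\|\pi D\phi_tv_F\|$ is the area of the image of the parallelogram spanned by $Y(z)$ and $v_F$. This area grows at a rate larger than $\nu$, and (5) follows.

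### 5.2. The radius and the perturbation

Let $B_r$ be the union of the closed balls of radius $r$ about the singularities of $C$. The difference of two $X$-orbit segments in one ball of $B_{2r}$ solves a linear equation $\dot w=A(t)w$, where $\sup\|A(t)-A\|\to0$ as $r\to0$. So does the vector $X$ along an orbit. For small $r$, the solutions of such equations have the following two properties.

**(L1)** If $|w^s(0)|\le|(w^c,w^u)(0)|$, then $|w(t)|\ge\frac12e^{-(\alpha+\varepsilon)t}|w(0)|$. Moreover $|w^s(t)|\le\frac a2|w(t)|$ once $t$ exceeds a fixed constant.

**(L2)** If $|w^u(0)|\ge\frac1{10}|w(0)|$, then $|w(t)|\ge\frac1{10}e^{(\beta-\varepsilon)t}|w(0)|$.

Both follow by differentiating the norms of the components, which shows in particular that the two cones in the hypotheses are forward invariant.

We impose three more conditions, all valid for small $r$.

**(R1)** For $Y$ near $X$ and $z\in\Lambda_Y\cap B_r$, the angle between $F_z$ and $E^c\oplus E^u$ is less than $a/4$.

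**(R2)** At each singularity, the $X$-orbits starting in $W^u_{\rm loc}\cap\partial B_r$ stay in the chart for time $2N$, with $\frac d{dt}\log|z|>\nu$. In particular $|z|>4r$ during $[N,2N]$.

For the third condition, let $D=W^u_{\rm loc}(\sigma)\cap\partial B_r$. Let $\mathbf e$ be a unit vector in $E^c(\sigma)$, viewed as a constant field in the chart. Take a nonzero smooth function $\chi:\mathbb R\to[0,1]$ supported in $(2r,4r)$, and prescribe
$$P(z)=\chi(|z|)\,\mathbf e\qquad\text{on }W^u_{\rm loc}(\sigma).$$
For $z\in D$ put
$$I(z)=\int_0^ND\phi_{-t}P(\phi_tz)\,dt,\qquad m(z)=\int_0^Ne^{\alpha t}\chi(|\phi_tz|)\,dt .$$
By (R2), $m_0=\min_Dm$ is positive. As $r\to0$ we have $I(z)=m(z)(\mathbf e+o(1))$. Meanwhile the directions of $X(z)$ and of the chords of $W^u_{\rm loc}(\sigma)\cap B_{2r}$ approach $E^u$, which is orthogonal to $\mathbf e$. So for small $r$:

**(R3)** Let $z\in D$, let $v\in\mathcal N_z$ be such a chord, and let $\Delta\ne0$. Then $\tilde v=v+\Delta\,\pi I(z)$ makes an angle less than $a/2$ with $E^c\oplus E^u$, and $|\tilde v|\ge\frac12(|v|+m_0|\Delta|)$.

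Fix $r$, and let $L$ be large. A *long passage* of an orbit is a maximal time interval spent in $B_r$ whose length is at least $L$, possibly infinite. As $L\to\infty$, the exit points of long passages approach the local unstable manifolds. By (R2), for large $L$ successive long passages are separated by more than $N$ units of time.

Extend $P$ to a smooth field with $|P|\le1$, supported in $\{2r<|z|<4r\}$ and very close to $W^u_{\rm loc}(\sigma)$. If the support is thin enough, then by (R2) and continuity:

**(P)** An orbit that meets $\operatorname{supp}P$ ended a long passage less than $N$ units of time earlier.

Put $X_s=X+sP$ and $C_s=C(\sigma,X_s)$. For small $s$, property (P) and the separation of long passages hold for $X_s$, and $C_s\subset\Lambda_{X_s}$. Outside its long passages, an orbit in $C_s$ stays a definite distance from the singularities. Note that $X_s=X$ on $B_{2r}$.

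### 5.3. Orbits determine the parameter

**Lemma 4.** *If $L$ is large enough, there are $\delta,s_0,K>0$ with the following property. Let $|s|,|s'|\le s_0$. Let $z(t)$ be an $X_s$-orbit in $C_s$ and $z'(t)$ an $X_{s'}$-orbit, with $z(0),z'(0)\in D$. If $d(z(t),z'(t))\le\delta$ for $0\le t\le T+1$, then $|s-s'|\le Ke^{-\nu T}$.*

*Proof.* We may assume $\Delta:=s'-s\ne0$ and $T\ge2N$. The objects $\phi,\psi,\pi,\mathcal C_a$ now refer to $X_s$. All $o(\cdot)$ terms are uniform as $\delta,s_0\to0$.

Let $t\le T$ be a time that is not interior to a long passage of $z$. There is a unique small $\tau(t)$ such that
$$z'(t+\tau(t))=\exp_{z(t)}v(t),\qquad v(t)\in\mathcal N_{z(t)},$$
and both $\tau(t)$ and $v(t)$ are $O(\delta)$.

Suppose $[t,t+\ell]$ consists of such times and $\ell\le2N$. Then $v(t+\ell)$ is the image of $v(t)$ under the Poincaré map of $X_{s'}$ between the two normal discs. This map is $C^1$ in $(v,s')$, uniformly by compactness. Hence
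$$v(t+\ell)=\psi_\ell\Big(v(t)+\Delta\,\pi\!\int_0^\ell D\phi_{-u}P(z(t+u))\,du\Big)+o(|v(t)|+|\Delta|).\tag{6}$$

Divide $[0,\infty)$, at times $0=t_0<t_1<\cdots$, into the long passages of $z$ and *steps* of length between $N$ and $2N$. The first interval is a step. Put $c=\frac12m_0\min_D|X|$, which does not depend on $L$. We prove by induction that
$$v(t_i)\in\mathcal C_a,\qquad \|v(t_i)\|\ge c\,e^{\nu t_i}|\Delta|\qquad(i\ge1,\ t_i\le T).\tag{7}$$

*The first step.* The vector $v(0)$ is a chord of $W^u_{\rm loc}(\sigma)$, and the integral in (6) equals $I(z(0))+o(1)$. By (R1) and (R3),
$$v(t_1)=\psi_{t_1}\tilde v+o(|\tilde v|),\qquad \tilde v\in\mathcal C_a,\qquad \|\tilde v\|\ge c|\Delta| .$$
So (5) gives (7) for $i=1$.

*A later step $[t_i,t_{i+1}]$.* If $t_i<L$, no long passage has ended in $(0,t_i]$. By (P), the integral in (6) then vanishes.

If $t_i\ge L$, then (7) gives $|\Delta|\le\mathrm{const}\cdot e^{-\nu L}|v(t_i)|$. This constant, the integral, and the norms of $\psi_\ell^{\pm1}$ are all bounded independently of $L$.

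In both cases $|\Delta|=O(|v(t_i)|)$. So if $L$ is large and $\delta,s_0$ are small, $v(t_{i+1})$ equals $\psi_\ell v(t_i)$ up to an arbitrarily small relative error. Then (5) propagates (7).

*A long passage $[t_-,t_+]$, of length $\ell\ge L$.* During the passage both orbits lie in one ball of $B_{2r}$, where both fields equal $X$. We compare them twice, synchronizing once at the entrance and once at the exit. Put
$$v_\pm=v(t_\pm),\qquad X_\pm=X(z(t_\pm)),\qquad \tau=\tau(t_+)-\tau(t_-),$$
$$w_\pm(t)=z'(t+\tau(t_\pm))-z(t).$$
Then $w_\pm(t_\pm)=v_\pm$, and
$$w_+(t_-)=v_-+\tau\,(X_-+o(1)),\qquad w_-(t_+)=v_+-\tau\,(X_++o(1)).\tag{8}$$

The speed $|X|$ is bounded above on $B_r$ and bounded below on $\partial B_r$. For large $L$, applying (L2) to $X(z(t))$ therefore forces $|X_-^u|<|X_-|/10$. By (R1), $|X_-^s|\le|X_-|/40$. Since $v_-\perp X_-$, it follows that $|v_-^c|\le|v_-|/8$. Since $v_-\in\mathcal C_a$, we also have $|v_-^s|\le|v_-|/8$. So (L2) applies to $w_-$:
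$$|w_-(t)|\ge\tfrac1{10}e^{(\beta-\varepsilon)(t-t_-)}|v_-| .\tag{9}$$

By (8) and $v_-\perp X_-$,
$$|w_+(t_-)|\ge\tfrac12\big(|v_-|+|\tau||X_-|\big),\qquad |w_+^s(t_-)|\le\tfrac14|w_+(t_-)| .$$
So (L1) applies to $w_+$. Together with (R1) it gives $v_+\in\mathcal C_a$, and it also gives
$$|\tau||X_-|\le4e^{(\alpha+\varepsilon)\ell}|v_+| .$$
Inserting this in the second formula of (8), we get $|w_-(t_+)|\le\mathrm{const}\cdot e^{(\alpha+\varepsilon)\ell}|v_+|$. Comparison with (9) yields
$$\|v_+\|\ge\mathrm{const}\cdot e^{(\beta-\alpha-2\varepsilon)\ell}\|v_-\| .$$
These positive constants depend only on the bounds for $|X|$ on $\partial B_r$. For large $L$ the right side is at least $e^{\nu\ell}\|v_-\|$. This completes the proof of (7).

*Conclusion.* Let $t_i$ be the last division time with $t_i\le T$. If the next interval is a step, then $T-t_i\le2N$. Since $\|v(t_i)\|$ is bounded, (7) proves the lemma.

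If the next interval is a long passage, the proof of (9) is still valid up to time $T$. Since $|w_-(T)|\le4r$ and $\beta-\varepsilon>\nu$, we get $|v(t_i)|\le40r\,e^{-\nu(T-t_i)}$. Again (7) proves the lemma. ∎

### 5.4. Counting

Choose $\nu'$ with $h_{\rm top}(X|_C)<\nu'<\nu$. For some large $T_0$, the set $C$ has a $(T_0,\delta/4)$-spanning set with $n\le e^{\nu'T_0}$ points. By (F1) we can decrease $s_0$ so that the following holds for $|s|\le s_0$: every $X_s$-orbit segment of length $T_0$ in $C_s$ stays within $\delta/2$ of the $X$-orbit of one of these $n$ points.

Let $\mathcal B=\{s:\ |s|\le s_0,\ C_s\ne\{\sigma\}\}$. For each $s\in\mathcal B$, (F1) provides a point of $C_s\cap D$. Its orbit over $[0,jT_0]$ is coded by a word of length $j$ in $n$ symbols. By Lemma 4, two parameters with the same word differ by at most $Ke^{-\nu(jT_0-1)}$. So the outer Lebesgue measure of $\mathcal B$ is at most
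$$n^jKe^{-\nu(jT_0-1)}\le Ke^{\nu}e^{-(\nu-\nu')jT_0},$$
which tends to $0$ as $j\to\infty$. This proves the first assertion of Theorem C.

For the second, a $C^k$-generic field $X$ has hyperbolic singularities and is a continuity point of each map $Y\mapsto C(\sigma_Y,Y)$. A nontrivial class of $\sigma$ therefore stays nontrivial for $X+sP$ for all small $s$. By the first assertion, its entropy is at least $\lambda$. ∎

## 6. Proof of Theorem B

Let $X$ be a generic star field. Theorem C, applied to $X$ and to $-X$, excludes the zero entropy alternative of (F6). So every nontrivial class is isolated and contains a periodic orbit. Trivial classes are isolated by (F1). Since $CR(X)$ is compact, there are finitely many classes. By (F2), each one is a singularity or a homoclinic class, possibly reduced to a periodic orbit. This proves part 1.

Let $\mathcal O$ be the open and dense set of (F7). For $Y\in\mathcal O$, let $n(Y)\in\mathbb N\cup\{\infty\}$ be the number of classes. Every class of such a $Y$ contains a hyperbolic critical element. By (F1), finitely many hyperbolic critical elements in distinct classes remain in distinct classes after a small perturbation. So $n$ is lower semicontinuous on $\mathcal O$.

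The sets $\{n\le m\}$, $m\in\mathbb N$, are thus closed in $\mathcal O$, and by part 1 their union is residual. By Baire's theorem, every nonempty open subset of $\mathcal O$ contains a nonempty open set on which $n$ is bounded. Within that set, the points where $n$ is maximal form a nonempty open set. This proves part 2. ∎
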